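\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Derivative Gaussian multiplicative chaos - The left tail and the
Mabuchi path integral}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Lacoin, Rhodes and Vargas on the left tail of
derivative Gaussian multiplicative chaos, in every dimension $d$ and for all
$0<\gamma<\sqrt{2d}$, and show that on cubes the tail has a universal rate
constant. As a consequence we construct the Liouville--Mabuchi path integral
for all $0<\gamma<2$ on closed surfaces of every genus.
\end{abstract}

\medskip

\noindent
\textbf{2020 AMS Classification:} 60G15, 60G57, 60F10, 81T08, 81T40

\section{Introduction}

Exponentials of logarithmically correlated Gaussian fields, constructed by
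Kahane \cite{K85}, have found uses in turbulence, in random matrix theory and
above all in two-dimensional quantum gravity. For the general theory we refer
to \cite{B17}, \cite{RV14}, \cite{S16}, and for the Liouville path integral to
\cite{DKRV16}, \cite{GRV19}. When gravity is coupled to matter with a small
mass, the Liouville action is accompanied by the Mabuchi K-energy
\cite{BFK14}, \cite{FKZ12}, and this brings in a second, less understood
function of the field.

Let $X$ be a centered Gaussian field on an open set $O\subset\R^d$ with
covariance
\begin{equation}\label{cov}
K(x,y)=-\ln|x-y|+g(x,y),\qquad g\in C^\infty(O\times O).
\end{equation}
If $X^\varepsilon$ denotes a mollification and $0<\gamma<\sqrt{2d}$, the
multiplicative chaos and the derivative chaos are
\begin{equation}\label{def}
W_\gamma(f):=\lim_{\varepsilon\searrow0}\int dx\,f\,
e^{\gamma X^\varepsilon-\frac{\gamma^2}{2}\E((X^\varepsilon)^2)},\qquad
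D(f):=\partial_\gamma W_\gamma(f).
\end{equation}
Informally $D(f)=\int dx\,fXe^{\gamma X}$. Although $ye^{\gamma y}$ is bounded
below, renormalization destroys this bound, and $D(f)$ takes arbitrarily
negative values for $f\geq0$. Its right tail is heavy, so absolute moments
say little about its left tail. Yet it is the left tail which decides whether
$D$ may be placed in a Gibbs factor.

For the two-dimensional free field and $\gamma<1$, Lacoin, Rhodes and Vargas
\cite{LRV22} proved a Gaussian upper bound for this tail. Combining it with a
small deviation estimate for $W_\gamma$ (see also \cite{BOW24}), they
constructed the Liouville--Mabuchi path integral for $\gamma<1$ on surfaces of
genus at least two. This range excludes, for instance, the value
$\gamma=\sqrt{8/3}$ of pure gravity. They conjectured that the true behavior,
for all $\gamma<2$ and large $v$, is
\begin{equation}\label{conj}
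\exp(-Cv^{4/\gamma^2})\leq\P(D<-v)\leq\exp(-cv^{4/\gamma^2}).
\end{equation}

The analogous question on a tree was answered by Bonnefont and Vargas
\cite{BV23} for a branching random walk in the $L^4$ phase, and by Chen, Huang
and Ma \cite{CHM25} for a branching Wiener process in the whole subcritical
phase. These models obey an exact branching recursion. For a field in the
continuum, \eqref{conj} has to our knowledge remained open for every $\gamma$.

A similar difficulty occurs in the Edwards polymer model, where the
self-intersection local time loses its sign upon centering. Varadhan
\cite{V69}, and for fractional Brownian motion Grothaus, Oliveira, da Silva and
Streit \cite{GOSS11}, overcome it by an argument which is also Nelson's
\cite{N66}. At a finite cutoff there is a deterministic lower bound; the
cutoff is adapted to the level one wants to exclude; the remainder is
controlled by a power rate of convergence. Here the lower bound is of order
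$-\varepsilon^{-\gamma^2/2}$, but the rate holds only in $L^p$ with
$p<2d/\gamma^2$, and Chebyshev's inequality gives no more than a power tail.
We shall instead insert the $p$-th power responsible for the rate into an
exponential supermartingale. This reduces the problem to a differential
inequality in one space variable. The corresponding equation is the local
potential approximation of the renormalization group \cite{F87}, comparison
arguments for such flows go back to \cite{BK87}, and our trial function is
modelled on the classical subsolution $u-Lu^p$ of the KPP equation.

The resulting estimate (Theorem \ref{T1}) is uniform under arbitrary shifts of
the field. From it we obtain \eqref{conj} in every dimension and for all
subcritical $\gamma$. On cubes we go beyond the conjecture and prove that the
rate constant exists and is universal (Theorem \ref{T2}); we do not compute
its value. We then show that the quantum K-energy has a doubly exponential
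left tail, like the renormalized self-intersection local time of planar
Brownian motion \cite{BC04}. This yields the path integral for all $\gamma<2$
and in every genus (Theorem \ref{T3}). Section 2 fixes the notation, Section 3
contains the theorems, and three auxiliary lemmas are proved in the Appendix.

\section{Preliminaries}

We fix $0<\gamma<\sqrt{2d}$ and $1<p<\min\{2,2d/\gamma^2\}$, and put
\[
b:=d-\frac{\gamma^2}{2},\qquad q:=\frac db,\qquad \bar g(x):=g(x,x).
\]
The exponent conjugate to $q$ is $2d/\gamma^2$. The letters $c,C$ stand for
positive constants whose values may change. Test functions are bounded and
measurable, with compact support.

The limit $W=W_\gamma$ in \eqref{def} exists in $L^1$. It is a function of $X$
which does not depend on the approximation, be it a mollification or a
martingale \cite{B17}, \cite{S16}. The derivative in \eqref{def} is taken in
probability, and its existence is recalled below. It agrees with the limit of
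the derivatives of the approximations, since these converge for complex
parameters close to $\gamma$ \cite{JSW19}, \cite{L22}. For bounded measurable
$h$, the derivative chaos of the shifted field $X+h$ is
\[
D^h(f):=D(fe^{\gamma h})+W(fhe^{\gamma h}).
\]
A subscript will indicate the field when necessary. If $X=X'+Y$, where $Y$ is
a continuous centered Gaussian field independent of $X'$ with variance
$\tau(x)$, then differentiation of the corresponding identity for $W_\gamma$
gives
\begin{equation}\label{split}
D_X^h(f)=D_{X'}^{h+Y-\gamma\tau}\big(fe^{\gamma^2\tau/2}\big).
\end{equation}

We use one reference field. Let $k=\rho*\rho$, where $\rho$ is the multiple of
$(1/4-|x|^2)_+^{d+2}$ for which $k(0)=1$. Then $k$ is radial, vanishes for
$|x|\geq1$, and $\hat k\geq0$. By the asymptotics of Bessel functions,
$k\in C^{2d+4}$ and
\begin{equation}\label{kappa}
\kappa(R):=\int_R^\infty dr\,r^{d-1}\hat k(r)\asymp(1+R)^{-2d-5}.
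\end{equation}
Let $X_t(x)$, $t\geq0$, $x\in\R^d$, be the centered Gaussian process with
\[
\E(X_t(x)X_{t'}(x'))=\int_0^{t\wedge t'}du\,k(e^u(x-x')).
\]
For fixed $x$ it is a standard Brownian motion. We write $X^\star:=X_\infty$,
$D_\star:=D_{X^\star}$ and $X^{(s)}:=X^\star-X_s$. The covariance $K^{(s)}$ of
$X^{(s)}$ vanishes at distances $\geq e^{-s}$, and near the diagonal it equals
$-\ln|x-y|-s+g_\star+o(1)$ with a constant $g_\star$. Since $X^{(s)}$ has the
law of $X^\star(e^s\cdot)$,
\begin{equation}\label{scale}
D^h_{X^{(s)}}(f)\stackrel{\rm law}{=}
D_\star^{h(e^{-s}\cdot)}\big(e^{-ds}f(e^{-s}\cdot)\big).
\end{equation}
By Lemma \ref{L1} in the Appendix, $D_\star^h(f)$ exists and is the $L^p$ limit
as $t\to\infty$ of
\begin{equation}\label{mart}
D^h_t(f):=e^{\gamma^2t/2}\int dx\,f\,y_te^{\gamma y_t},\qquad
y_t:=h+X_t-\gamma t.
\end{equation}

We call $X$ nondegenerate on a compact set $F\subset O$ if
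$\langle\varphi,K\varphi\rangle>0$ for all nonzero $\varphi\in H^{-d/2}$
supported in $F$. By Lemma \ref{L2} this holds on small balls, and it implies
that for all large $s$ we may realize $X$ in the interior of $F$ as
\begin{equation}\label{dec}
X=X^{(s)}+Y,\qquad \E(Y^2)=\bar g+s-g_\star,
\end{equation}
with an independent Gaussian field $Y$ of class $C^d$. Together with
\eqref{split} and Lemma \ref{L1}, this shows for every field \eqref{cov} that
$D^h(f)$ exists, is integrable, and satisfies
\begin{equation}\label{mean}
\E(D^h(f))=\int dx\,fhe^{\gamma h}.
\end{equation}

Finally, let $M$ be a closed connected oriented surface of Euler
characteristic $\chi$, with a metric of constant curvature and unit area. The
free field on $M$ has the covariance $G$ determined by
$-\Delta G(\cdot,y)=2\pi(\delta_y-1)$ and $\int dx\,G(x,y)=0$. In isothermal
charts $G$ has the form \eqref{cov}, so $W$ and $D$ are defined as before, with
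$dx$ the area measure. On $M$ we put
$\bar g(x):=\lim_{y\to x}(G(x,y)+\ln{\rm dist}(x,y))$.

Let $Q:=2/\gamma+\gamma/2$. Choose finitely many distinct points $z_i$,
possibly none, and weights $\alpha_i<Q$, and let
$h_\alpha:=\sum_i\alpha_iG(z_i,\cdot)$. The Liouville measure, its mass and its
normalization are
\[
\mathcal A(dx):=e^{\gamma h_\alpha+\gamma^2\bar g/2}W(dx),\qquad
A:=\mathcal A(M),\qquad\mu:=\mathcal A/A .
\]
It is known \cite{DKRV16}, \cite{GRV19} that
\begin{equation}\label{mom}
\E(A^r)<\infty\quad\mbox{for}\quad
-\infty<r<\min\Big\{\frac4{\gamma^2},\ \min_i\frac2\gamma(Q-\alpha_i)\Big\}.
\end{equation}
Differentiating the density of $\mathcal A$ in $\gamma$ leads to
$A':=D^{h_\alpha+\gamma\bar g}(e^{-\gamma^2\bar g/2})$, see Lemma \ref{L3} for
the singularities at the $z_i$. The renormalized entropy and the quantum
K-energy at unit area are
\begin{equation}\label{SK}
\mathcal S:=\frac{\gamma A'}{A}-\ln A,\qquad
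\mathcal K:=2q\,\mathcal S-2\chi\iint G\,d\mu\,d\mu .
\end{equation}
At cutoff $\varepsilon$, $\mathcal S$ is a nonnegative relative entropy minus
$\frac{\gamma^2}{2}\ln(1/\varepsilon)$, just as in Varadhan's situation. The
factor $q=(1-\gamma^2/4)^{-1}$ is the quantum correction found in
\cite{LRV22}. For $\beta,\mu_0>0$ the Liouville--Mabuchi path integral is, up
to a constant factor, the distribution of the field $a+X+h_\alpha$, $a\in\R$,
under
\begin{equation}\label{PI}
\exp\Big(\gamma\sigma a-\mu_0e^{\gamma a}A
-\beta\big(\mathcal K+2q\ln(e^{\gamma a}A)\big)\Big)\,da\,d\P,
\end{equation}
where $\sigma:=(\sum_i\alpha_i-Q\chi)/\gamma$.

\section{Theorems and Proofs}

\begin{theorem}\label{T1}
(i) Let $X$ be a field \eqref{cov} and $\Lambda\subset O$ compact, or
$X=X^\star$ and $\Lambda=\R^d$, or $X$ the free field on $\Lambda=M$. There is
a constant $C$ such that
\[
\ln\E\big(e^{-D^h(f)}\big)\leq C\int dx\,(f+f^q)
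\]
for all test functions $f\geq0$ supported in $\Lambda$ and all bounded
measurable $h$.\newline
(ii) There are $\delta>0$ and a bounded function $\omega\geq0$ with
$\omega(y)\to0$ as $|y|\to\infty$ such that, if $0\leq f\leq\delta$,
\[
\ln\E\big(e^{-D_\star^h(f)}\big)\leq\int dx\,f\,\omega(h).
\]
\end{theorem}
\noindent\textbf{Proof.} For functions of $a>0$ and $y\in\R$ let
\[
\mathcal L:=-ba\,\partial_a-\gamma\partial_y+\tfrac12\partial_y^2+d .
\]
The function $u(a,y):=aye^{\gamma y}$ satisfies $\mathcal Lu=0$. We shall find
$\delta$, $\omega$ and a function $U$ such that, for $a\leq\delta$,
\begin{equation}\label{U}
-a\,\omega(y)\leq U\leq u,\qquad
\mathcal LU\geq\tfrac12\|k\|_1(\partial_yU)^2 .
\end{equation}

\medskip

\noindent
{\bf The trial function:} Take a smooth function $n$ with
$n(y)\geq\max\{1/2,|y|\}$ and $n(y)=|y|$ for $|y|\geq1$. For $y_0\geq2$ put
\[
[y]:=y_0\,n(y/y_0),\qquad v(a,y):=a[y]e^{\gamma y}.
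\]
The first two derivatives of $\ln[y]$ are $O(1/y_0)$, uniformly in $y$. Hence
\[
\mathcal L(v^p)=\Big(-(p-1)\big(d-p\gamma^2/2\big)+O(1/y_0)\Big)v^p .
\]
We fix $y_0$ so large that $\mathcal L(v^p)\leq-c_0v^p$ with $c_0>0$ and
$0<\partial_yv\leq(\gamma+1)v$. Note that $|u|\leq v$ and
$|\partial_yu|\leq(\gamma+1)v$, and that $u=v$ for $y\geq y_0$. Next choose
\[
L:=\max\Big\{1,\frac{2\|k\|_1(\gamma+1)^2}{c_0}\Big\},\quad
v_*:=(pL)^{-1/(p-1)}\leq1,\quad \delta:=\frac{v_*}{y_0e^{\gamma y_0}}.
\]
Let $\Theta(v):=Lv^p$ for $v\leq v_*$, and continue $\Theta$ beyond $v_*$ by
its tangent, which has slope one. Then $0\leq\Theta'\leq1$ and
$0\leq\Theta(v)\leq v$. Define
\[
U:=u-\Theta(v).
\]
Clearly $U\leq u$. Moreover $U\geq0$ for $y\geq y_0$ and $U\geq-2v$ everywhere.
This gives the first part of \eqref{U}, with
$\omega(y):=2[y]e^{\gamma y}1_{\{y\leq y_0\}}$.

Where $v<v_*$ we have $|\partial_yU|\leq2(\gamma+1)v$ and
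$\mathcal LU\geq c_0Lv^p\geq c_0Lv^2$, so the differential inequality holds by
the choice of $L$. Where $v>v_*$ and $a\leq\delta$ we have $y>y_0$. There $u=v$,
so $U$ is the positive constant $(1-1/p)v_*$ and $\mathcal LU=dU>0$. Thus
\eqref{U} holds off the curve $v=v_*$.

\medskip

\noindent
{\bf The reference field:} At a point $x$ with $f(x)>0$ put
\[
a_t:=fe^{-bt},\qquad t_0:=\frac1b\ln^+(f/\delta),
\]
so that $a_t\leq\delta$ for $t\geq t_0$. The time $t_0(x)$ is the adapted
cutoff. By \eqref{mart}, $D_T^h(f)=e^{dT}\int dx\,u(a_T,y_T)$. Let
$T\geq\sup t_0$ and apply It\^o's formula to $e^{dt}U(a_t,y_t)$ on $[t_0,T]$.
This is allowed because $\Theta'$ is locally Lipschitz on $(0,\infty)$, and the
process spends no time on the curve $v=v_*$. After integration over $x$,
\eqref{U} gives
\begin{equation}\label{ito}
D_T^h(f)\geq-\int dx\,e^{dt_0}a_{t_0}\omega(y_{t_0})+N_T
+\frac{\|k\|_1}{2}\int_0^Tdt\,e^{dt}\int dx\,\psi_t^2 .
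\end{equation}
Here $\psi_t:=1_{\{t\geq t_0\}}\partial_yU(a_t,y_t)$ is bounded, and
$N_T:=\int dx\int_0^Te^{dt}\psi_t(x)\,dX_t(x)$ is a continuous martingale. By
Young's convolution inequality,
\[
\frac{d\langle N\rangle_t}{dt}
=e^{2dt}\iint dx\,dx'\,\psi_t(x)\psi_t(x')k(e^t(x-x'))
\leq\|k\|_1e^{dt}\int dx\,\psi_t^2 .
\]
Hence the last term of \eqref{ito} is at least $\langle N\rangle_T/2$, and we
can use $\E(e^{-N_T-\langle N\rangle_T/2})\leq1$. As for the first term,
\[
e^{dt_0}a_{t_0}=f\max\{1,f/\delta\}^{q-1}\leq C(f+f^q),
\]
and if $f\leq\delta$ then $t_0=0$ and $y_{t_0}=h$. Letting $T\to\infty$, Fatou's
lemma yields (ii), and also (i) for $X^\star$.

\medskip

\noindent
{\bf General fields:} Divide $\Lambda$ into finitely many pieces, each
relatively compact in a ball on which \eqref{dec} holds. By H\"older's
inequality it suffices to treat one piece. Condition on $Y$ and use
\eqref{split} and \eqref{scale}. The test function is multiplied by a bounded
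deterministic factor, whereas $Y$ enters only through the shift, on which the
bound for $X^\star$ does not depend.
\hfill$\blacksquare\medskip$

\begin{theorem}\label{T2}
(i) Let $X$ be a field \eqref{cov} or the free field on $M$. Let $h$ be bounded
and measurable, and let $f\geq0$ be a test function which is bounded away from
zero on some ball. Then, for all large $v$,
\[
\exp\big(-Cv^{2d/\gamma^2}\big)\leq\P\big(D^h(f)<-v\big)
\leq\exp\big(-cv^{2d/\gamma^2}\big).
\]
(ii) There is a constant $c_{d,\gamma}\in(0,\infty)$, depending only on $d$ and
$\gamma$, with the following property. If a field \eqref{cov} is nondegenerate
on a compact neighborhood of a closed cube $\Lambda$, and $h$ is smooth, then
\[
\lim_{v\to\infty}v^{-2d/\gamma^2}
\ln\P\big(D^h(e^{-\gamma^2\bar g/2}1_\Lambda)<-v\big)
=-c_{d,\gamma}|\Lambda|^{1-2d/\gamma^2}.
\]
\end{theorem}

For $d=2$, part (i) is \eqref{conj}. For $h=\gamma\bar g$ the variable in (ii)
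is the derivative in $\gamma$ of the Liouville measure
$W_\gamma(e^{\gamma^2\bar g/2}1_\Lambda)$. For $h=0$ and constant $\bar g$ it is
a multiple of $D(1_\Lambda)$.

\medskip

\noindent\textbf{Proof.} (i) It is enough to show that, for large $\lambda$,
\begin{equation}\label{lap}
c\lambda^q\leq\ln\E\big(e^{-\lambda D^h(f)}\big)\leq C\lambda^q .
\end{equation}
Indeed, Markov's inequality then gives the upper bound for the tail. The
Paley--Zygmund inequality for $e^{-\lambda D^h(f)}$ gives
$\P(D^h(f)<-c\lambda^{q-1}/2)\geq\frac14e^{-C(2\lambda)^q}$, which is the lower
bound. The second inequality in \eqref{lap} is Theorem \ref{T1}. For the first
one we use
\begin{equation}\label{DV}
\ln\E\big(e^{-\lambda D^h(f)}\big)\geq-\lambda\E_\Q(D^h(f))-{\rm Ent}(\Q|\P)
\end{equation}
with a measure $\Q$ under which the field is flat and high on a cube.

Restrict $X$ to a relatively compact neighborhood of the support of $f$. Let
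$B$ be a small cube, in a chart in the case of $M$, on which $f\geq c$ and near
which \eqref{dec} holds. By Lemma \ref{L2}, finitely many linear conditions
ensure that a function in $C_c^\infty(B)$ belongs to the Cameron--Martin space.
(On $M$ the only condition is to have mean zero.) Take a nontrivial linear
combination of sufficiently many disjoint bump functions, with values in
$[0,1]$ and each equal to one on a ball, which meets these conditions. Dividing
by the coefficient of largest modulus, we get a Cameron--Martin function
$\phi\in C_c^\infty(B)$ with $\phi\leq1$ and $\phi=1$ on a ball.

Divide $B$ into $n^d$ equal cells and put $t:=\ln n$. Let $\psi_i$ be rescaled
translates of a smooth probability density, one supported in each cell, and let
$Z_i:=X(\psi_i)+\zeta_i$ with independent standard normal $\zeta_i$. The field
$\bar X:=\E(X|Z)$ is smooth and independent of $X-\bar X$. We claim that its
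variance satisfies
\begin{equation}\label{tau}
\tau(x)=t+O(1),\qquad x\in B.
\end{equation}
For $x$ in the $i$-th cell write $\bar X(x)=Z_i+R$. By \eqref{cov},
$\E(Z_i^2)=t+O(1)$ and $\E(Z_iR)=K\psi_i(x)-\E(Z_i^2)=O(1)$. Furthermore,
\[
R=\E\big((X-X^{(t)})(x)-Z_i\,\big|\,Z\big)+\E(X^{(t)}|Z)(x).
\]
The first term has bounded variance, even before conditioning. Since
${\rm Cov}(Z)\geq I$, the second has variance at most
$\sum_j(K^{(t)}\psi_j(x))^2$. This sum has boundedly many nonzero terms, all
bounded, and \eqref{tau} follows.

The law of $X-\bar X$ is that of $X$ given $Z=0$. Its density is proportional
to $\exp(-\frac12\sum_iX(\psi_i)^2)$, so its relative entropy is at most
$\frac12\ln\det{\rm Cov}(Z)$. Order the cells so that consecutive ones are
adjacent. The variables $Z_1,Z_2-Z_1,Z_3-Z_2,\ldots$ have the same covariance
determinant as $Z$, and all but the first have bounded variance. By Hadamard's
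inequality the entropy is at most $Cn^d$.

Let $\Q$ be the law of $X-\bar X+m$, where $m:=(\gamma t-C_1)\phi$. The shift
adds $O(t^2)$ to the entropy. Under $\Q$ the variable $D^h(f)$ becomes
$D_{X-\bar X}^{h+m-\gamma\tau}(fe^{\gamma^2\tau/2})$, so by \eqref{mean}
\[
\E_\Q(D^h(f))=\int dx\,f\,(h+m-\gamma\tau)\,e^{\gamma(h+m)-\gamma^2\tau/2}.
\]
By \eqref{tau} we can fix $C_1$ so that $h+m-\gamma\tau\leq-1$ on $B$ for large
$n$. The integrand is then negative on $B$, and at most $-cn^{\gamma^2/2}$ where
$\phi=1$. Outside $B$ it is bounded above, as $m=0$ and $\tau\geq0$. Thus the
right side of \eqref{DV} is at least $c\lambda n^{\gamma^2/2}-Cn^d$ for large
$n$. Taking for $n$ the integer part of a small multiple of $\lambda^{1/b}$
proves \eqref{lap}.

\medskip

\noindent
(ii) For $\ell>0$ let
\[
z_\ell(\lambda):=\ln\E\big(e^{-\lambda D_\star(1_{[0,\ell]^d})}\big),\qquad
P_\ell:=\ell^{-d}\liminf_{\lambda\to\infty}\lambda^{-q}z_\ell(\lambda).
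\]
The function $z_\ell$ is convex, nonnegative by Jensen's inequality, and zero
at the origin. Hence it is nondecreasing for $\lambda\geq0$. The spectral
density of $X^\star$ is at least $c(1+|\xi|)^{-d}$, so every
$w\in H^d([0,\ell]^d)$ has an extension whose Cameron--Martin norm is at most
$C_\ell\|w\|_{H^d}$. The Cameron--Martin formula and H\"older's inequality give,
for $r>1$,
\begin{equation}\label{CM}
z_\ell(\lambda/r)-C_{\ell,r}\|w\|_{H^d}^2\leq
\ln\E\big(e^{-\lambda D^w_\star(1_{[0,\ell]^d})}\big)
\leq z_\ell(r\lambda)+C_{\ell,r}\|w\|_{H^d}^2 .
\end{equation}

By \eqref{dec}, \eqref{split} and \eqref{scale}, for every large $s$ the
variable in (ii) has the law of
\begin{equation}\label{red}
e^{-\gamma^2g_\star/2}e^{-bs}D_\star^V(1_B).
\end{equation}
Here $B$ is a cube of side $\ell_0:=e^s|\Lambda|^{1/d}$, and $V$ is a Gaussian
field of class $C^d$ on $B$, not centered, independent of $(X_t)$. Put
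$\mathcal Z(\lambda):=\E(e^{-\lambda D_\star^V(1_B)})$. We shall prove
\begin{equation}\label{sand}
|B|P_{\ell_0}\leq\liminf_{\lambda\to\infty}\frac{\ln\mathcal Z(\lambda)}{\lambda^q}
\leq\limsup_{\lambda\to\infty}\frac{\ln\mathcal Z(\lambda)}{\lambda^q}
\leq|B|\liminf_{\ell\to\infty}P_\ell .
\end{equation}
Now $e^{-bqs}|B|=|\Lambda|$, and $\ell_0$ can be any large number. Therefore
\eqref{red} and \eqref{sand} imply that $P:=\lim P_\ell$ exists, and that the
logarithmic Laplace transform of the variable in (ii) is asymptotic to
$P'|\Lambda|\lambda^q$, with $P':=e^{-q\gamma^2g_\star/2}P$. By \eqref{lap},
$0<P'<\infty$. Kasahara's Tauberian theorem \cite[Theorem 4.12.7]{BGT87} states
that the logarithm of the tail is then asymptotic to
$-\sup_{\lambda>0}(\lambda v-P'|\Lambda|\lambda^q)$, which is the assertion.

The first inequality in \eqref{sand} follows from \eqref{CM} and Jensen's
inequality in $V$. For the last one we cut $B$ into small independent cubes.
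The difficulty is that the large scales may shift the field on such a cube too
much for \eqref{CM} to be useful. We show that those cubes contribute
almost nothing.

\medskip

\noindent
{\bf Choice of a scale:} Fix $r>1$, with conjugate exponent $r'$, and $\ell>1$.
Define $T$ by $r'\lambda e^{-bT}=\delta$, so that $e^{dT}=C_r\lambda^q$. Put
$y_t:=V+X_t-\gamma t$, and let $\mathcal F_t$ be generated by $V$ and
$(X_u)_{u\leq t}$. The indices $j,n$ will run through the nonnegative multiples
of $\theta:=b^{-1}\ln r$, and $J$ is the largest such multiple not exceeding
$T$. The Gaussian fields
\[
\eta_j:=y_{T-j}-y_{T-j-\theta}\quad(j<J),\qquad\eta_J:=y_{T-J}
\]
are independent and their sum is $y_T$. Let
\[
E_j:=e^{-dj}\int_Bdx\,\big(\eta_j^2+e^{-2d(T-j)}|\nabla^d\eta_j|^2\big),
\]
and $E_j:=0$ for $j>J$. As a Gaussian vector in $L^2(B)$, the pair
$(\eta_j,e^{-d(T-j)}\nabla^d\eta_j)$ has bounded second moment, and its
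covariance operator has norm at most $C_re^{-d(T-j)}$. Hence
$\ln\E(\exp(c_re^{dT}E_j))\leq C_re^{d(T-j)}$, and by independence
\[
\ln\E\Big(\exp\Big(c_re^{dT}\sum_jE_j\Big)\Big)\leq C_re^{dT}.
\]
Let $d\Q_\lambda:=\mathcal Z(\lambda)^{-1}e^{-\lambda D_\star^V(1_B)}d\P$. By
Theorem \ref{T1} and Jensen's inequality,
\[
{\rm Ent}(\Q_\lambda|\P)\leq\ln\mathcal Z(2\lambda)-2\ln\mathcal Z(\lambda)
\leq C\lambda^q .
\]
The entropy inequality now gives $\sum_j\E_{\Q_\lambda}(E_j)\leq C_r$. From here
on $\lambda\to\infty$ along a sequence which realizes the upper limit in
\eqref{sand} and along which each $\E_{\Q_\lambda}(E_j)$ has a limit $e_j$. Then
$\sum_je_j<\infty$.

For fixed $n$ put $S:=T-n$ and
\[
R_n:=e^{-dn}\int_Bdx\,\big((y_T-y_S)^2+e^{-2dS}|\nabla^dy_S|^2\big).
\]
Since $y_T-y_S=\sum_{j<n}\eta_j$ and $y_S=\sum_{j\geq n}\eta_j$, the triangle and
Cauchy--Schwarz inequalities give $R_n\leq C_r\sum_je^{-d|j-n|/2}E_j$. Moreover
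$\sum_je^{-d|j-n|/2}e_j\to0$ as $n\to\infty$. Thus there are $\epsilon_n\to0$,
with $\epsilon_n\geq1/(n+1)$, such that
$\Q_\lambda(R_n\leq\epsilon_n)\geq1/2$ for each $n$ and all large $\lambda$. In
other words,
\begin{equation}\label{restr}
\mathcal Z(\lambda)\leq2\,\E\big(e^{-\lambda D_\star^V(1_B)}
1_{\{R_n\leq\epsilon_n\}}\big).
\end{equation}

Pack $B$ with a grid of cubes of side $\ell e^{-S}$ at mutual distance
$e^{-S}$. For large $\lambda$ the uncovered volume is at most $C/\ell$. Norms on
such a cube are computed after dilating it to $[0,\ell]^d$. Call it low if
$\|y_S\|_{H^d}^2\leq\epsilon_n^{1/2}e^{dn}$, and let $\Gamma$ be the union of the
low cubes.

\medskip

\noindent
{\bf The region $\Gamma$:} Given $\mathcal F_S$, the set $\Gamma$ is known and
the contributions of the cubes are independent. By \eqref{split} and
\eqref{scale}, on each of them $\lambda$ is replaced by
$\nu_n:=\lambda e^{-bS}=\delta e^{bn}/r'$. There are at most
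$|B|\ell^{-d}(\lambda/\nu_n)^q$ cubes, and $e^{dn}=C_r\nu_n^q$. Hence \eqref{CM}
yields
\begin{equation}\label{low}
\lambda^{-q}\ln\E\big(e^{-r\lambda D_\star^V(1_\Gamma)}\big)\leq
|B|\ell^{-d}\nu_n^{-q}z_\ell(r^2\nu_n)+C_{\ell,r}\epsilon_n^{1/2}.
\end{equation}
The $\nu_n$ form a geometric sequence of ratio $r$ and $z_\ell$ is
nondecreasing. So the lower limit of the right side, as $n\to\infty$, is at
most $r^{3q}|B|P_\ell$.

\medskip

\noindent
{\bf The region $B\setminus\Gamma$:} Assume $R_n\leq\epsilon_n$. By Markov's
inequality, the cubes on which
\[
\|y_T-y_S\|_{L^2}^2+\|\nabla^dy_S\|_{L^2}^2>\epsilon_n^{3/4}e^{dn}
\]
have total volume at most $\ell^d\epsilon_n^{1/4}$. Consider any other cube which
is not low. By Poincar\'e's inequality there is a polynomial $\Pi$ of degree less
than $d$ such that, for large $n$,
\[
\|y_S-\Pi\|_{H^d}+\|y_T-\Pi\|_{L^2}\leq C_\ell\,\epsilon_n^{3/8}e^{dn/2},\qquad
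\|\Pi\|_{H^d}\geq\tfrac12\epsilon_n^{1/4}e^{dn/2}.
\]
By compactness, the measure of $\{|\Pi|\leq\epsilon\|\Pi\|_{H^d}\}$ tends to zero
with $\epsilon$, uniformly over nonzero polynomials of this degree. As
$1/4<1/3<3/8$, it follows that $|y_T|\geq\epsilon_n^{1/3}e^{dn/2}$ outside a
fraction $o(1)$ of the cube. Here $o(1)$ refers to $n\to\infty$ and is uniform in
$\lambda$. Since $\epsilon_n^{1/3}e^{dn/2}\to\infty$, Theorem \ref{T1} (ii), with
\eqref{split} and \eqref{scale}, shows that on the
$\mathcal F_T$-measurable event $\{R_n\leq\epsilon_n\}$
\begin{equation}\label{high}
\ln\E\big(e^{-r'\lambda D_\star^V(1_{B\setminus\Gamma})}\big|\mathcal F_T\big)
\leq\delta e^{dT}\int_{B\setminus\Gamma}dx\,\omega(y_T)
\leq C_r\lambda^q\Big(\frac1\ell+o(1)\Big).
\end{equation}

Apply H\"older's inequality with exponents $r,r'$ to \eqref{restr}, and insert
\eqref{low} and \eqref{high}. Letting first $\lambda$ and then $n$ tend to
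infinity, we obtain
\[
\limsup_{\lambda\to\infty}\lambda^{-q}\ln\mathcal Z(\lambda)
\leq r^{3q}|B|P_\ell+C_r/\ell ,
\]
where $C_r$ does not depend on $\ell$. Taking $\ell\to\infty$ and then
$r\searrow1$ completes the proof of \eqref{sand}.
\hfill$\blacksquare\medskip$

\begin{theorem}\label{T3} Let $0<\gamma<2$, let $M$ have arbitrary genus, and
let $\alpha_i<Q$.\newline
(i) For all $s\geq0$,
\[
\P(\mathcal S<-s)\leq C\exp\big(-ce^{4s/\gamma^2}\big),\qquad
\P(\mathcal K<-s)\leq C\exp\big(-ce^{s/(2q)}\big).
\]
In particular $e^{-\beta\mathcal K}$ is integrable for every $\beta\geq0$. If
there are no points $z_i$, then also
$\P(\mathcal S<-s)\geq\exp(-Ce^{4s/\gamma^2})$ for large $s$.\newline
(ii) For $\beta,\mu_0>0$ the measure \eqref{PI} is finite if and only if
$2q\beta<\sigma$. In that case the area $e^{\gamma a}A$ has, after
normalization, the Gamma law with shape $\sigma-2q\beta$ and rate $\mu_0$.
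\end{theorem}
\noindent\textbf{Proof.} (i) Let $R\geq2$ and $\varepsilon:=e^{-C_0R}$. If $C_0$
is large, then \eqref{mom}, Lemma \ref{L3} and Markov's inequality show that,
outside an event of probability $Ce^{-cR}$,
\begin{equation}\label{good}
|\ln A|\leq R,\qquad
\sup_y\int\mu(dx)\,\ln^+\frac{\varepsilon}{{\rm dist}(x,y)}\leq1 .
\end{equation}
Let $\Psi$ consist of the zero function and the functions
\[
\psi_y(x):=-2\ln({\rm dist}(x,y)+\varepsilon)-\ln R,
\]
where $y$ runs through an $\varepsilon$-net of $M$ with at most
$C\varepsilon^{-2}$ points. Then $\int dx\,e^\psi\leq C$ for all $\psi\in\Psi$.
For $\psi\in\Psi$ and an integer $|j|\leq R+1$ put
\[
\lambda:=Re^{-j},\qquad\gamma h:=\ln\lambda-\frac{\ln R+\psi}{q},\qquad
f:=(Re^\psi)^{1/q}e^{-\gamma^2\bar g/2}.
\]
Then $\int dx\,(f+f^q)\leq CR$, and
\begin{align}
D^{h_\alpha+\gamma\bar g+h}(f)&=\lambda\big(A'+A\mu(h)\big)\nonumber\\
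&=\frac{\lambda A}{\gamma}
\Big(\mathcal S+\ln(\lambda A)-\frac{\ln R+\mu(\psi)}{q}\Big).\label{id}
\end{align}
The constant in Theorem \ref{T1} is independent of the shift. By Lemma \ref{L3}
and Fatou's lemma the theorem therefore applies to \eqref{id}, although
$h_\alpha$ is unbounded. Thus \eqref{id} is less than $-C_1R$ with probability at
most $e^{(C-C_1)R}$. There are at most $e^{CR}$ pairs $(\psi,j)$. So for large
$C_1$, outside an event of probability $Ce^{-cR}$, \eqref{good} holds and all the
variables \eqref{id} are at least $-C_1R$. Choosing $j=\lfloor\ln A\rfloor$, for
which $R\leq\lambda A\leq eR$, we get
\begin{equation}\label{gibbs}
q\,\mathcal S\geq\max_{\psi\in\Psi}\mu(\psi)-(q-1)\ln R-C .
\end{equation}

The choice $\psi=0$ gives $\mathcal S\geq-\frac{\gamma^2}{4}\ln R-C$, which is
the bound for $\mathcal S$. Since $G$ is bounded below, it implies the bound for
$\mathcal K$ when $\chi\leq0$.

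On the sphere the two terms of \eqref{SK} compete, as in the logarithmic
Hardy--Littlewood--Sobolev inequality \cite{CL92}. If $y'$ is a point of the net
within distance $\varepsilon$ of $y$, then
\[
2G(x,y)\leq\psi_{y'}(x)+\ln R+2\ln^+\frac{\varepsilon}{{\rm dist}(x,y)}+C .
\]
By \eqref{good}, $2\iint G\,d\mu\,d\mu\leq\max_\Psi\mu(\psi)+\ln R+C$. Together
with \eqref{gibbs} this yields $\mathcal K\geq-2q\ln R-C$, as required.

For the lower bound, note that
$\gamma A'=A(\mathcal S+\ln A)\geq-e^{-\mathcal S-1}$. Hence $A'<-e^{s}/\gamma$
forces $\mathcal S<-s$, and Theorem \ref{T2} (i) applies to $A'$.

\noindent
(ii) In the variable $t:=e^{\gamma a}A$ the measure \eqref{PI} is the product of
\[
\gamma^{-1}t^{\sigma-2q\beta-1}e^{-\mu_0t}\,dt\qquad\mbox{and}\qquad
A^{-\sigma}e^{-\beta\mathcal K}\,d\P .
\]
The second factor is nonzero, because $\mathcal K$ is finite by Lemma \ref{L3}.
The first is finite exactly when $\sigma>2q\beta$. In that case $\sigma>0$, so the
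second is finite by (i), \eqref{mom} and the Cauchy--Schwarz inequality.
\hfill$\blacksquare\medskip$

In genus $\mathbf h\geq2$ and without points $z_i$, the condition in (ii) reads
$\beta<\frac{\mathbf h-1}{2}\big(\frac4{\gamma^2}-\frac{\gamma^2}4\big)$, which is
the range obtained in \cite{LRV22} for $\gamma<1$. At fixed area only the second
factor remains. By H\"older's inequality it is finite for every $\beta>0$ as soon
as $r=-\sigma$ lies in the range \eqref{mom}. For all $\gamma<2$ this covers the
torus, and the sphere with three points of weight $\gamma$.

\section*{Appendix}

The first lemma is the usual $L^p$ argument for complex chaos, cf.~\cite{JSW19},
\cite{L22}.

\begin{lemma}\label{L1}
For test functions $f$ supported in a fixed ball, $D_\star(f)$ exists and is the
$L^p$ limit of $D^0_t(f)$. Moreover $\E(D_\star(f))=0$ and
\[
\|D_\star(f)\|_{L^p}+\|W_{X^\star}(f)\|_{L^p}\leq C\|f\|_\infty .
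\]
\end{lemma}
\noindent\textbf{Proof.} For complex $z$ let
$W^z_t:=\int dx\,fe^{zX_t-z^2t/2}$. For an integer $n$ and $t\in[n,n+1]$, write
$W^z_t-W^z_n$ as a sum over the cubes of a grid of mesh $e^{-n}$. Given $X_n$, the
terms are centered and fall into $2^d$ families of independent variables. The
inequality $\E|\sum\xi_i|^p\leq C\sum\E|\xi_i|^p$ of von Bahr and Esseen, valid
for independent centered variables, gives
\[
\E|W_t^z-W_n^z|^p\leq C\|f\|_\infty^p\,e^{-(p-1)dn}\,
\E\big|e^{zX_n(0)-z^2n/2}\big|^p .
\]
At $z=\gamma$ the right side is
$C\|f\|_\infty^pe^{-(p-1)(d-p\gamma^2/2)n}$. So it decays exponentially,
uniformly in a complex disc around $\gamma$. The $L^p$-valued analytic functions
$W^z_t$ converge uniformly on that disc, and Cauchy's formula gives the claims.
\hfill$\blacksquare\medskip$

The next lemma adapts decompositions from \cite{JSW19} and \cite{AJJ22} to our
kernel $k$.

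\begin{lemma}\label{L2}
Let $F\subset O$ be compact, and let $\mathcal N$ be the space of
$\varphi\in H^{-d/2}$ supported in $F$ with $\langle\varphi,K\varphi\rangle=0$.
\newline
(i) $\mathcal N$ is finite dimensional. Every smooth function supported in the
interior of $F$ and annihilated by $\mathcal N$ lies in the Cameron--Martin space
of the restriction of $X$ to that interior.\newline
(ii) If $F$ is a sufficiently small ball around a given point, then
$\mathcal N=\{0\}$.\newline
(iii) If $\mathcal N=\{0\}$, then \eqref{dec} holds for all large $s$.
\end{lemma}
\noindent\textbf{Proof.} We absorb the factor $(2\pi)^{-d}$ into $d\xi$. The
Fourier transform of $K^{(s)}$ is $|\xi|^{-d}(\kappa(0)-\kappa(e^{-s}|\xi|))$.
Letting $s\to-\infty$ in this formula identifies the transform of $-\ln|x|$, away
from the origin, as $\kappa(0)|\xi|^{-d}$. Cutting off the logarithm smoothly at
large distances changes this at infinity by a rapidly decreasing function. Hence,
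for $\varphi$ supported in $F$,
\begin{equation}\label{gard}
\langle\varphi,K\varphi\rangle=
\kappa(0)\int_{|\xi|\geq1}d\xi\,|\xi|^{-d}|\hat\varphi|^2+\mathcal B(\varphi),
\end{equation}
where the quadratic form $\mathcal B$ is continuous in every $H^{-m}$. We fix
$m>(3d+5)/2$.

(i) By \eqref{gard} and Rellich's theorem, the nonnegative form $K$ is a compact
perturbation of a coercive form on the elements of $H^{-d/2}$ supported in $F$. So
$\mathcal N$ is finite dimensional and $K$ is coercive on its orthogonal
complement. A function $\phi$ as in the statement thus satisfies
$\langle\phi,\varphi\rangle^2\leq C\langle\varphi,K\varphi\rangle$, which
characterizes the Cameron--Martin space.

(ii) Otherwise there are null vectors of norm one in $H^{-m}$ whose supports
shrink to the point. By \eqref{gard} they are bounded in $H^{-d/2}$. A subsequence
converges in $H^{-m}$ to a nonzero element of $H^{-d/2}$ supported at one point,
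and no such distribution exists.

(iii) For $s\geq0$,
\[
\langle\varphi,(K-K^{(s)})\varphi\rangle\geq
\int_{|\xi|\geq1}d\xi\,\frac{\kappa(e^{-s}|\xi|)}{|\xi|^{d}}|\hat\varphi|^2
+\mathcal B(\varphi)-Ce^{-ds}\|\varphi\|_{H^{-m}}^2 .
\]
Suppose that the left side is negative for some $s_n\to\infty$ and $\varphi_n$ with
$\|\varphi_n\|_{H^{-m}}=1$. By \eqref{kappa} the $\varphi_n$ are bounded in
$H^{-(3d+5)/2}$. Along a subsequence they converge in $H^{-m}$ to some
$\varphi\neq0$, and their Fourier transforms converge pointwise. Fatou's lemma and
\eqref{gard} give $\varphi\in H^{-d/2}$ and $\langle\varphi,K\varphi\rangle\leq0$, a
contradiction. Thus $K-K^{(s)}$ is a covariance for all large $s$. By \eqref{kappa}
it is of class $C^{2d+4}$, so the corresponding field $Y$ has a $C^d$ version.
\hfill$\blacksquare$

\begin{lemma}\label{L3}
Let $M_n$ be obtained from $M$ by removing coordinate discs of radius $e^{-n}$
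around the $z_i$. For bounded measurable $f,h$ the limit
\[
D^{h_\alpha+h}(f):=\lim_{n\to\infty}D^{h_\alpha+h}(f1_{M_n})
\]
exists almost surely. Moreover, there is $r>0$ such that for $0<\varepsilon\leq1$
\[
\E\Big(\Big(\sup_y\int\mathcal A(dx)\,
\ln^+\frac{\varepsilon}{{\rm dist}(x,y)}\Big)^r\Big)\leq C\varepsilon^c .
\]
\end{lemma}
\noindent\textbf{Proof.} Use \eqref{dec} in a chart centered at $z_i$, and let
$\xi_n$ be the contribution of the annulus $e^{-n-1}\leq|x|<e^{-n}$. There the field
$X-X^{(n)}$ has variance $n+O(1)$, and its oscillation has Gaussian tails uniformly
in $n$. By the Borel--Cantelli lemma its supremum norm on the annulus is $o(n)$,
almost surely. From \eqref{split}, \eqref{scale} and Lemma \ref{L1} we get
\[
\E\big(|\xi_n|\,\big|\,X-X^{(n)}\big)\leq
e^{-bn+\gamma(\alpha_i-\gamma)n+o(n)}=e^{-\gamma(Q-\alpha_i)n+o(n)}.
\]
By Markov's inequality, $|\xi_n|$ exceeds $n^2$ times this conditional expectation
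only finitely often. Hence $\sum|\xi_n|<\infty$.

For the second claim we use the multifractal bound \cite{RV14}
\[
\E\big(W(B(y,\varepsilon))^r\big)\leq C\varepsilon^{\gamma Qr-\gamma^2r^2/2},
\qquad0<r<4/\gamma^2 .
\]
For $r=p$ the exponent exceeds $2$, so a covering argument gives
$\E(\sup_yW(B(y,\varepsilon))^p)\leq C\varepsilon^c$. For small $r$ the exponent
exceeds $\gamma\alpha_ir$, so summation over annuli gives
$\E(\mathcal A(B(z_i,\varepsilon))^r)\leq C\varepsilon^c$. Now
\[
\mathcal A(B(y,\varepsilon))\leq\sum_i\mathcal A(B(z_i,\varepsilon^\eta))
+C\varepsilon^{-C\eta}W(B(y,\varepsilon)),
\]
and for small $\eta,r>0$ it follows that
$\E(\sup_y\mathcal A(B(y,\varepsilon))^r)\leq C\varepsilon^c$. It remains to bound
the integral in the statement by $\sum_{j\geq0}\mathcal A(B(y,\varepsilon e^{-j}))$.
\hfill$\blacksquare$

\end{document}
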